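\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amsthm,amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Ohat}{\hat{O}}
\newcommand{\Otil}{\tilde{O}}
\newcommand{\polylog}{\mathrm{polylog}}
\newcommand{\lev}{\mathrm{lev}}
\newcommand{\fin}{\mathrm{in}}
\newcommand{\fout}{\mathrm{out}}
\newcommand{\MM}{\mathrm{MM}}
\newcommand{\one}{\mathbf{1}}

\title{Approximating Vertex Connectivity in Matrix Multiplication Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Huang, Long, Saranurak and Wang proved, under clique conjectures, that all-pairs vertex connectivity in undirected graphs needs $n^{4-o(1)}$ time without fast matrix multiplication and $n^{\omega(1,2,1)-o(1)}$ time with it. They asked whether matrix multiplication really helps. We show that it does once an arbitrarily small constant relative error is allowed. Our algorithms also handle polynomially bounded vertex weights:
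\begin{enumerate}
\item all-pairs and Steiner vertex connectivity can be $(1+\epsilon)$-approximated in $n^{\omega(1,2,1)+o(1)}\le n^{3.125+o(1)}$ time,
\item single-source vertex connectivity can be $(1+\epsilon)$-approximated in $n^{\omega+o(1)}\le n^{2.25+o(1)}$ time, and
\item all-pairs vertex connectivity can be $\polylog(n)$-approximated in $n^{\omega+o(1)}$ time, or in $mn^{1+o(1)}$ time without fast matrix multiplication.
\end{enumerate}
In weighted graphs, a smaller exponent than $\omega$ in the last item would give the same exponent for Boolean matrix multiplication. The main tool is an algorithm that, after almost-linear preprocessing, approximates any vertex-capacitated maximum flow value from $n^{o(1)}$ products of the adjacency matrix with a vector. We do not determine the complexity of computing the exact values.
\end{abstract}

\section{Introduction}

Let $G$ be an undirected graph with $n$ vertices and $m$ edges. The \emph{vertex connectivity} of two non-adjacent vertices is the least number, or the least total weight, of other vertices whose removal separates them. One such value takes a single maximum flow, and hence $\Ohat(m)$ time \cite{CKL22}.\footnote{$\Otil(\cdot)$ suppresses factors polylogarithmic in $n$, and $\Ohat(\cdot)$ suppresses factors $n^{o(1)}$.} In a dense graph, repeating this computation solves the single-source problem (SSVC) in $\Ohat(n^3)$ time and the all-pairs problem (APVC) in $\Ohat(n^4)$ time.

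Huang, Long, Saranurak and Wang \cite{HLSW23} showed that both bounds are optimal for \emph{combinatorial} algorithms, meaning those without fast matrix multiplication, under the 4-clique conjecture. Under a variant of it they obtained the quartic bound also for the Steiner problem, which asks only for the smallest value among a set of terminals. For unrestricted algorithms their conditional lower bound for APVC is $n^{\omega(1,2,1)-o(1)}$, and they asked whether matrix multiplication can get around the combinatorial bounds. With weights, even sparse graphs need $n^{3-o(1)}$ time, by a reduction from 3-Orthogonal Vectors \cite{AKT20}.

Faster algorithms are known in restricted regimes. For unweighted graphs, Trabelsi \cite{Tra25} solves APVC in $\Ohat(m^2)$ time, and Akmal and Jin \cite{AJ23} find all values below $k$ in $\Otil(k^2n^{\omega})$ time. Neither helps when the graph is dense and the values are large. There the answers can be \emph{verified} in subquartic time \cite{Tra25}, but a subquartic algorithm for all-pairs maximum flow in dense directed graphs is listed as open in \cite{Tra26}. For the undirected problem on dense weighted graphs, we know of no published subquartic algorithm even for approximate values. This leads to the following question.
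\begin{center}
\emph{Can many vertex connectivity values be computed\\ for the price of a few matrix multiplications?}
\end{center}

\subsection{Our Results}

We answer the question positively for approximate values. Throughout, vertex weights are positive integers bounded by $n^{O(1)}$, and an $\alpha$-approximation of $\kappa$ is a number in $[\kappa,\alpha\kappa]$. The algorithms are randomized and correct with high probability.

\paragraph{Approximation within $1+\epsilon$ (Section~\ref{sec:eps}).}
Our main result lowers the all-pairs exponent from $4$ to the exponent in the general lower bound of \cite{HLSW23}.

\begin{theorem}\label{thm:main}
For every $\epsilon\in(0,1]$, in an undirected vertex-weighted graph, the APVC and Steiner vertex connectivity problems can be $(1+\epsilon)$-approximated in $\Ohat(n^{\omega(1,2,1)})\cdot\epsilon^{-O(1)}$ time. The SSVC problem can be $(1+\epsilon)$-approximated in $\Ohat(n^{\omega})\cdot\epsilon^{-O(1)}$ time.
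\end{theorem}

The current bounds are $\omega\le 9/4$ \cite{Ope26} and $\omega(1,2,1)\le 25/8$ \cite{Uzn26,ABZ26}. A pair therefore costs $\Ohat(n^{1.125})$ amortized time, in a graph that may have $\Theta(n^2)$ edges. Our proofs do not depend on these numerical values.

\paragraph{Approximation within a polylogarithmic factor (Section~\ref{sec:polylog}).}
The exact single-source and all-pairs problems are separated by a factor of $n$ in \cite{HLSW23}. With a coarser approximation, we solve the all-pairs problem within the single-source time bound.

\begin{theorem}\label{thm:polylog}
In an undirected vertex-weighted graph, the APVC problem can be $\polylog(n)$-approximated in $\Ohat(n^{\omega})$ time, and by a combinatorial algorithm in $\Ohat(mn)$ time.
\end{theorem}

On sparse weighted graphs the second bound is $\Ohat(n^2)$. This is the size of the output, and it is a factor $n$ below the conditional lower bound for exact values \cite{AKT20}. On dense weighted graphs, any polynomial-factor approximation computes a Boolean matrix product (Lemma~\ref{lem:bmm}). So neither $n^{\omega}$ nor the combinatorial $n^3$ can be improved polynomially without the same improvement for that problem. Table~\ref{tab} collects the bounds.

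\begin{table}[h]
\centering\small
\caption{Running times for vertex-weighted undirected graphs, with $\epsilon$ fixed}\label{tab}
\medskip
\begin{tabular}{|l|c|c|}
\hline
 & Single-source & All-pairs and Steiner\\ \hline
exact, one flow per pair \cite{CKL22} & $\Ohat(mn)$ & $\Ohat(mn^2)$\\ \hline
factor $1+\epsilon$, Theorem~\ref{thm:main} & $\Ohat(n^{\omega})$ & $\Ohat(n^{\omega(1,2,1)})$\\ \hline
factor $\polylog(n)$, Theorem~\ref{thm:polylog} & $\Ohat(\min\{mn,n^{\omega}\})$ & $\Ohat(\min\{mn,n^{\omega}\})$\\ \hline
\end{tabular}
\end{table}

\paragraph{Discussions and Open Problems.}
These results fall short of the question in \cite{HLSW23} as it was posed, since that question concerns exact values. For the same reason we do not claim that Theorem~\ref{thm:main} is optimal: the reduction in \cite{HLSW23} creates a relative gap of only $\Theta(1/n)$. It would be very interesting to reach the exponent $\omega(1,2,1)$ for exact values or for directed graphs, and to obtain a constant factor in Theorem~\ref{thm:polylog}.

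\subsection{Technical Overview}\label{sec:overview}

Suppose a flow algorithm reads the edges only by multiplying the adjacency matrix with vectors. Then many executions can advance together, and one step of all of them is one matrix product. Trabelsi \cite{Tra25} uses such a product to verify many cuts at once. To \emph{compute} the values at the same cost, each execution must finish within $n^{o(1)}$ products.

The obstacle is that flow paths can be long. Iterative methods quickly find a flow that is nearly conserved at each vertex, but the errors add up along a path. For edge capacities, Sherman \cite{She13} controls the errors on a fixed family of cuts and repairs them at the end. For vertex capacities, the closest work we know is the parallel algorithm of Haeupler, Jiang, Long, Saranurak and Wang \cite{HJLSW25}. It shortens paths using shortcut graphs built for the lengths that arise during an execution. We need one structure that serves all executions.

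We use a vertex expander hierarchy, in the style of \cite{LS22,LPS25}. It partitions the vertices into sets that we call \emph{cores}, and we combine two of its properties. First, small conservation errors can be repaired cheaply if they cancel exactly on every core. Second, contracting the cores leaves a graph of tree-depth $o(\log n)$, in which every simple cycle has length $n^{o(1)}$.

So we write a linear program whose variables are short closed walks in the contracted graph, called \emph{tours}. Every combination of tours is conserved exactly on each core, so conservation at single vertices need only hold approximately. Every true flow is a combination of tours, so nothing is lost. The quality of the hierarchy then affects only the precision to which the program must be solved.

We solve the program by Young's method for mixed packing and covering \cite{You01}. There are too many tours to list, so we handle them by counting, as Cohen \cite{Coh95} and Awerbuch, Khandekar and Rao \cite{AKR07} do with short paths. The counting needs only matrix-vector products.

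For Theorem~\ref{thm:polylog}, we classify a path by the highest core it visits. Up to a polylogarithmic factor, the flow between $u$ and $v$ in one class is the smaller of the amounts that $u$ and $v$ can send to that core separately. These amounts depend on one endpoint only.

\subsection{Organization}

Section~\ref{sec:prelim} fixes notation and states the hierarchy. Sections~\ref{sec:eps} and~\ref{sec:polylog} prove Theorems~\ref{thm:main} and~\ref{thm:polylog}. Section~\ref{sec:hier} constructs the hierarchy.

\section{Preliminaries}\label{sec:prelim}

Let $G=(V,E)$ have weights $w:V\to\{1,\dots,W\}$, where $W=n^{O(1)}$. We write $N(v)$ for the neighbors of $v$, and $d(S)=\sum_{v\in S}d(v)$ for any function $d$ on vertices. We assume that the input graph has no isolated vertices. Some statements are also applied to subgraphs. In those, $n$ is any upper bound on $|V|$, and high probability means $1-n^{-c}$ for a constant $c$ of our choice.

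\paragraph{Vertex connectivity.}
For $A,B\subseteq V$, let $\lambda_G(A,B)$ be the least weight of a vertex set that meets every path from $A$ to $B$. The set may intersect $A$ and $B$, and a vertex of $A\cap B$ counts as a path. By Menger's theorem, $\lambda_G(A,B)$ is also the largest value of a fractional packing of such paths that loads each $v$ by at most $w(v)$.

For distinct non-adjacent $u,v$, the vertex connectivity satisfies
\begin{equation}\label{eq:kappa}
\kappa_G(u,v)=\lambda_G(N(u),N(v)).
\end{equation}
Indeed, the interior of a $u$--$v$ path joins $N(u)$ to $N(v)$. Conversely, a minimal path from $N(u)$ to $N(v)$ avoids $u$ and $v$, so it is such an interior.

\begin{remark}\label{rem:adj}
In weighted graphs we consider only non-adjacent pairs, since other pairs have no vertex cut. In unweighted graphs, \cite{HLSW23} also allow adjacent pairs and count the edge as one path. The two sides of \eqref{eq:kappa} then differ by at most one. All values $\min\{\kappa_G(u,v),k\}$ can be found in $\Ohat(mk^3+n^2)$ time \cite[Lemma~5.3]{HLSW23}. Taking $k=\Theta(1/\epsilon)$, or a constant $k$ for Theorem~\ref{thm:polylog}, extends our theorems to these pairs.
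\end{remark}

\paragraph{Flows.}
We regard an edge as two opposite arcs. A \emph{flow} $f$ is any nonnegative function on arcs. Its totals entering and leaving $v$ are $\fin_f(v)$ and $\fout_f(v)$, and a loop contributes to both. It is a \emph{circulation} if $\fin_f=\fout_f$. A function $d:V\to\mathbb R$ is \emph{routable with congestion $\rho$} if some flow $g$ in $G$ has $\fout_g-\fin_g=d$ and $\fin_g\le\rho w$.

The digraph $G_{A,B}$ consists of $G$, a loop at every vertex of $V$, a new vertex $z$, and the arcs $(z,a)$ for $a\in A$ and $(b,z)$ for $b\in B$.

\begin{lemma}\label{lem:circ}
(a) If $0\le k\le\lambda_G(A,B)$, then $G_{A,B}$ has a circulation $f$ with $\fin_f(z)=k$ and $\fin_f(v)=w(v)$ for all $v\in V$.
(b) If a circulation $f$ in $G_{A,B}$ has $\fin_f(v)\le c\,w(v)$ for all $v\in V$, then $\fin_f(z)\le c\,\lambda_G(A,B)$.
\end{lemma}
\begin{proof}
For (a), close a path packing of value $k$ through $z$ and put the unused capacity on the loops. For (b), decompose $f$ into simple cycles. Every cycle through $z$ meets a fixed minimum $A$--$B$ cut.
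\end{proof}

\paragraph{Matrix multiplication and maximum flow.}
Let $\MM(N,s)\ge Ns+s^2$ be the time to multiply an $N\times s$ and an $s\times s$ zero-one matrix over the integers. Then $\MM(n,n)=\Ohat(n^\omega)$. Rectangular exponents are symmetric in their arguments, so $\MM(n^2,n)=\Ohat(n^{\omega(1,2,1)})$. An integral maximum flow and a minimum cut, with polynomially bounded integer capacities, can be computed in almost-linear time \cite{CKL22}, also deterministically \cite{BCK23}.

\paragraph{Linked hierarchies.}
Both algorithms start from the following structure.

\begin{definition}
A \emph{hierarchy} of height $L$ is a map $\lev:V\to\{1,\dots,L\}$. An \emph{$i$-cluster} is a connected component of the subgraph induced by the vertices of level at most $i$. Its vertices of level exactly $i$, if there are any, form a \emph{core} of level $i$. Thus the cores partition $V$. The hierarchy is \emph{$\rho$-linked} if every $d:V\to\mathbb R$ with $|d|\le w$ and with $d(P)=0$ for all cores $P$ is routable with congestion $\rho$.
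\end{definition}

\begin{lemma}\label{lem:hier}
In $\Ohat(|V|+|E|)$ time one can compute a hierarchy of height $L=O(\log n/\log\log n)$ that is $\rho$-linked with high probability, for an explicit $\rho=\polylog(n)\ge1$.
\end{lemma}

Hierarchies of this kind appear in \cite{LS22,LPS25}. We need this particular weighted form, so we prove it by standard methods in Section~\ref{sec:hier}.

\section{The $(1+\epsilon)$-Approximation for the APVC Problem}\label{sec:eps}

In this section we prove the following statement, from which Theorem~\ref{thm:main} follows. A \emph{product} means a multiplication of the adjacency matrix of $G$ by a zero-one vector, over the integers.

\begin{theorem}\label{thm:query}
After $\Ohat(|V|+|E|)$ preprocessing, which succeeds with high probability, the following holds. Given any $A,B\subseteq V$ and $\epsilon\in(0,1]$, a deterministic algorithm $(1+\epsilon)$-approximates $\lambda_G(A,B)$ using $Q$ products and $Q|V|$ further time, where $Q=n^{o(1)}\epsilon^{-O(1)}$. Consequently, any $N$ such queries can be answered in $O(Q\cdot\MM(N,|V|))$ time.
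\end{theorem}

The preprocessing is Lemma~\ref{lem:hier}. Fix $A$, $B$ and an integer $1\le k\le nW$. Our goal is to test approximately whether $\lambda_G(A,B)\ge k$. We work in $G_{A,B}$, set $w(z)=k$ and $\lev(z)=L+1$, and treat $\{z\}$ as one more core. Put
\[
\tau=2^L,\qquad \eta=1/\lceil 4\rho/\epsilon\rceil .
\]
We call a quantity \emph{small} if it is at most $(\tau\eta^{-1}\log n)^{O(1)}$. Since $L=o(\log n)$, a small quantity is $n^{o(1)}\epsilon^{-O(1)}$.

Section~\ref{sec:tours} sets up the linear program, Section~\ref{sec:pack} shows how to work with its variables implicitly, and Section~\ref{sec:final} solves it.

\subsection{The Tour Program}\label{sec:tours}

A tour is a walk that may jump between two vertices of the same core.

\begin{definition}
A \emph{tour} of level $i$ is a sequence of arcs $(u_1,v_1),\dots,(u_t,v_t)$ of $G_{A,B}$, with $1\le t\le\tau$, such that $\lev(u_1)=\lev(v_t)=i$, and for every $j<t$ the vertices $v_j$ and $u_{j+1}$ lie in a common core of level less than $i$.
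\end{definition}

For example, every loop is a tour. We identify a tour with the flow that counts the occurrences of each arc. A flow $f$ is \emph{balanced} if $\fin_f(P)=\fout_f(P)$ for every core $P$.

\begin{lemma}\label{lem:tours}
A flow in $G_{A,B}$ is balanced if and only if it is a nonnegative combination of tours.
\end{lemma}

\begin{proof}
Contract every core to a node, keeping all loops and parallel arcs. The balanced flows are exactly the circulations of the contracted digraph.

\begin{claim}\label{cl:higher}
In the contracted digraph, a walk between two distinct cores of level $i$ visits a core of level greater than $i$.
\end{claim}
\begin{proof}
There is only one core of level $L+1$, so $i\le L$. Every core of level at most $i$ is contained in one $i$-cluster, and no arc joins different $i$-clusters. A walk through such cores therefore stays in one $i$-cluster, which has at most one core of level $i$.
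\end{proof}

A tour of level $i$ becomes a walk between cores of level $i$ that visits no higher core. By the claim it is closed. So every tour is balanced.

Conversely, decompose a circulation of the contracted digraph into simple cycles. By the claim, every simple path or cycle has a unique core of highest level. Removing this core from a path leaves at most two paths of lower levels. By induction, a simple path with levels at most $i$ has at most $2^i-1$ cores. Removing the highest core from a cycle leaves a possibly empty path with levels at most $L$, so the cycle has at most $2^L=\tau$ arcs. Read from its highest core, the cycle is a tour.
\end{proof}

Define a matrix $M$ with one column for each tour $p$, and with rows $(v,\fout)$ and $(v,\fin)$ for each $v\in V\cup\{z\}$, by
\[
M_{(v,\fout),p}=\fout_p(v)/w(v),\qquad M_{(v,\fin),p}=\fin_p(v)/w(v).
\]

\begin{lemma}\label{lem:lp}
(a) If $\lambda_G(A,B)\ge k$, then $Mx=\one$ for some $x\ge0$.
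(b) If $(1-\eta)\one\le Mx\le\one$ for some $x\ge 0$, then $k\le(1+\epsilon)\lambda_G(A,B)$.
\end{lemma}

\begin{proof}
The circulation of Lemma~\ref{lem:circ}(a) is balanced, so Lemma~\ref{lem:tours} gives (a).

For (b), let $f=\sum_p x_p\,p$ and $d=\fin_f-\fout_f$. The hypothesis gives $|d|\le\eta w$. Since $f$ is balanced, $d$ sums to zero on every core, and in particular $d(z)=0$. By linkedness, some flow $g$ in $G$ has $\fout_g-\fin_g=d$ and $\fin_g\le\eta\rho w$. Then $f+g$ is a circulation. It sends at least $(1-\eta)k$ through $z$ and at most $(1+\eta\rho)w(v)$ through each $v\in V$. Lemma~\ref{lem:circ}(b) gives
\[
k\le\frac{1+\eta\rho}{1-\eta}\,\lambda_G(A,B)\le\frac{1+\epsilon/4}{1-\epsilon/4}\,\lambda_G(A,B)\le(1+\epsilon)\lambda_G(A,B).\qedhere
\]
\end{proof}

The flow $g$ is used only in the analysis. The algorithm does not store $x$ either, but only the vector $Mx$.

\subsection{Packing Tours with Matrix-Vector Products}\label{sec:pack}

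Write a tour as its string of rows $(u_1,\fout),(v_1,\fin),\dots,(u_t,\fout),(v_t,\fin)$. A family of tours is \emph{simple} if it consists of the tours accepted by a given deterministic finite automaton with a small number of states, whose transitions and acceptance condition take small time to evaluate. A computation is \emph{cheap} if it uses a small number of products, and further time at most $|V|$ times a small quantity.

\begin{lemma}\label{lem:count}
For a simple family $\mathcal T$, the sum of the columns of $M$ indexed by $\mathcal T$ can be computed cheaply.
\end{lemma}

The definition of a tour does not ask for its two ends to lie in the same core; that followed from the levels. The count therefore does not have to remember where a tour started.

\begin{proof}
Treat each level $i$ and each length $t$ separately. A tour is then a sequence of $2t$ vertices. Positions $1$ and $2t$ hold vertices of level $i$, and all other positions hold vertices of lower level. A vertex in an odd position is followed by an out-neighbor. A vertex in an even position is followed by a vertex of its own core.

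For a position $j$, a vertex $v$ and a state $s$, let $F_j(v,s)$ count the sequences of $j$ vertices that obey these rules, end in $v$, and leave the automaton in state $s$. Let $F'_j(v,s)$ count the ways to continue from this situation to an accepted tour. Both are zero if the level of $v$ is not allowed in position $j$. Then
\[
\sum_{j\text{ odd}}\ \sum_s F_j(v,s)F'_j(v,s)
\]
is the total of $\fout_p(v)$ over the accepted tours, and the sum over even $j$ is the total of $\fin_p(v)$.

To obtain $F_{j+1}$, for each state $s$ and each vertex $v'$ we add up $F_j(v,s)$ over the permitted predecessors $v$ of $v'$. We credit the result to the state reached from $s$ on reading $v'$. For odd $j$, this is one multiplication by the adjacency matrix of $G$ per state, plus $O(|V|)$ additions for the loops and the arcs at $z$. For even $j$, it is one summation over each core. The arrays $F'_j$ are computed in the same way from right to left. All counts have $O(\tau\log n)$ bits, so each multiplication splits into that many products with zero-one vectors.
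\end{proof}

Counting lets us compute an approximate blocking flow on a family of tours.

\begin{lemma}\label{lem:block}
For a simple family $\mathcal T$, one can cheaply compute $\Delta=Mx$ for some $x\ge0$ supported on $\mathcal T$, such that $\Delta\le\one$ and every tour of $\mathcal T$ contains a row $r$ with $\Delta_r\ge1/2$.
\end{lemma}

\begin{proof}
There are at most $\tau(n+1)^{2\tau}$ tours, and the entries of $M$ are at most $\tau$. So for some $J=O(\tau\log n)$, giving each tour of $\mathcal T$ the value $2^{-J}$ yields $\Delta\le\one$. Call a row \emph{full} if $\Delta_r\ge1/2$. Call a tour of $\mathcal T$ \emph{live} if it contains no full row. Repeatedly double the values of all live tours simultaneously.

A full row does not change and any other row at most doubles, so $\Delta\le\one$ is preserved. The set of live tours only shrinks, so all live tours have the same value. They form a simple family, since one extra rejecting state excludes the full rows. Hence Lemma~\ref{lem:count} gives the change in $\Delta$. Every nonzero entry of $M$ is at least $1/(nW)$, so no tour is live after $J+\lceil\log_2(nW)\rceil$ doublings.
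\end{proof}

\subsection{The Final Algorithm}\label{sec:final}

We now apply the method of Young \cite{You01}, taking the increments from Lemma~\ref{lem:block}.

\begin{lemma}\label{lem:solve}
There is a cheap test that accepts if $Mx^*=\one$ for some $x^*\ge0$, and that accepts only if $(1-\eta)\one\le Mx\le\one$ for some $x\ge0$.
\end{lemma}

\begin{proof}
Let $\gamma=\eta/5$, $h=\log_{1+\gamma}(2|V|+2)$ and $U=\lceil h/\gamma\rceil$. We maintain $y=Mx$, starting from $x=0$. For a row $r$ and a tour $p$, define
\[
a_r=(1+\gamma)^{y_r},\quad b_r=(1+\gamma)^{-y_r},\qquad a(p)=\sum_r M_{r,p}\,a_r,\quad b(p)=\sum_r M_{r,p}\,b_r .
\]
The test runs phases $j=0,1,\dots,2U$. Phase $j$ has threshold $\theta=(1+\gamma)^j$ and repeats the following step $4\tau U$ times.
\begin{enumerate}
\item Choose a simple family $\mathcal T$ with
\begin{equation}\label{eq:family}
\{p: a(p)\le\theta\, b(p)\}\subseteq\mathcal T\subseteq\{p: a(p)\le(1+\gamma)\theta\, b(p)\}.
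\end{equation}
\item Add to $y$ the vector $\Delta$ given by Lemma~\ref{lem:block}.
\item If $\max_r y_r\ge U$, stop. Accept if $\min_r y_r\ge(1-\eta)\max_r y_r$, and reject otherwise.
\end{enumerate}
On acceptance, $x/\max_r y_r$ is the required solution. The number of steps is small, so the next claim shows that the test is cheap.

\begin{claim}
A simple family satisfying \eqref{eq:family} can be specified cheaply.
\end{claim}
\begin{proof}
Each of $a(p)$ and $b(p)$ is a sum of at most $2\tau$ positive terms, one for each symbol of $p$. A row $r$ of vertex $v$ contributes $a_r/w(v)$ and $b_r/w(v)$, respectively. The automaton keeps the two partial sums in floating-point arithmetic, with relative error at most $\gamma/(32\tau)$ per rounding. This requires $O(\tau/\gamma)$ different mantissas. Since $0\le y_r<U$ at the start of a step, it requires $O(U+\log n)$ different exponents. So the number of states is small.

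The final sums $\hat a,\hat b$ are within a factor $1\pm\gamma/8$ of $a(p),b(p)$. The automaton accepts when $\hat a\le(1+\gamma/2)\theta\hat b$. Both inclusions follow from $\frac{1+\gamma/8}{1-\gamma/8}\le1+\gamma/3$ and $(1+\gamma/3)(1+\gamma/2)\le1+\gamma$.
\end{proof}

\begin{claim}\label{cl:phase}
Throughout phase $j$, every tour has $a(p)\ge(1+\gamma)^{j-1}b(p)$. Moreover, the test always stops.
\end{claim}
\begin{proof}
The vector $y$ only grows, so $a(p)/b(p)$ never decreases from its initial value $1$. Suppose a phase ends without stopping, and some tour then has $a(p)\le\theta b(p)$. This tour belonged to $\mathcal T$ in all $4\tau U$ steps of the phase. Each step added at least $1/2$ to one of its at most $2\tau$ rows. So some row reached $U$, a contradiction. This proves the first statement.

If the last phase ended without stopping, we would have $a_r\le(1+\gamma)^{2U}b_r$ for all $r$. Any loop would then give the same contradiction.
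\end{proof}

It remains to show that the test accepts when $Mx^*=\one$. Let $\Phi=\sum_r a_r$ and $\Psi=\sum_r b_r$. Then $\Phi=\sum_p x^*_p\,a(p)$ and $\Psi=\sum_p x^*_p\,b(p)$, so Claim~\ref{cl:phase} gives $\theta\le(1+\gamma)\Phi/\Psi$. By \eqref{eq:family}, every $p\in\mathcal T$ has $a(p)/\Phi\le(1+\gamma)^2b(p)/\Psi$. Since $\Delta$ is a nonnegative combination of the columns of these tours,
\[
\frac{\langle a,\Delta\rangle}{\Phi}\le(1+\gamma)^2\,\frac{\langle b,\Delta\rangle}{\Psi}.
\]
For $s\in[0,1]$, convexity gives $(1+\gamma)^s\le1+\gamma s$ and $(1+\gamma)^{-s}\le1-\frac{\gamma}{1+\gamma}s$. Hence the values $\Phi',\Psi'$ after the step satisfy
\[
\ln\frac{\Phi'}{\Phi}\le\gamma\frac{\langle a,\Delta\rangle}{\Phi}\le(1+\gamma)^3\cdot\frac{\gamma}{1+\gamma}\cdot\frac{\langle b,\Delta\rangle}{\Psi}\le(1+\gamma)^3\ln\frac{\Psi}{\Psi'}.
\]
Sum this over all steps. Initially $\Phi=\Psi=(1+\gamma)^h$. At the end $\Phi\ge(1+\gamma)^{y_{\max}}$ and $\Psi\ge(1+\gamma)^{-y_{\min}}$, where $y_{\max}$ and $y_{\min}$ are the extreme entries of $y$. Therefore
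\[
y_{\max}-h\le(1+\gamma)^3(y_{\min}+h).
\]
Finally $h\le\gamma U\le\gamma y_{\max}$, so
\[
y_{\min}\ge\Big(\frac{1-\gamma}{(1+\gamma)^3}-\gamma\Big)y_{\max}\ge(1-5\gamma)y_{\max}=(1-\eta)y_{\max},
\]
and the test accepts.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:query}]
By Lemmas~\ref{lem:lp} and~\ref{lem:solve}, a rejected $k$ exceeds $\lambda_G(A,B)$, and an accepted $k$ is at most $(1+\epsilon)\lambda_G(A,B)$. This stays true if we declare $0$ accepted and $nW+1$ rejected. Binary search finds an accepted $k$ with $k+1$ rejected, using $O(\log n)$ tests. As $\lambda_G(A,B)$ is an integer, we get $\lambda_G(A,B)\le k\le(1+\epsilon)\lambda_G(A,B)$.

For $N$ queries, run every unfinished execution until it asks for a product. Stack the requested vectors as the rows of a matrix, multiply it by the adjacency matrix, and resume. All executions finish within $Q$ such rounds.
\end{proof}

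\begin{proof}[Proof of Theorem~\ref{thm:main}]
By \eqref{eq:kappa}, the SSVC problem consists of at most $n$ queries and the APVC problem of at most $n^2$ queries. Apply Theorem~\ref{thm:query}. For the Steiner problem, return the smallest estimate over pairs of terminals.
\end{proof}

\section{The Polylogarithmic Approximation for the APVC Problem}\label{sec:polylog}

In this section we prove Theorem~\ref{thm:polylog} and the accompanying lower bound. Fix the hierarchy of Lemma~\ref{lem:hier}. For a core $P$ of level $i$, let $K_P$ be the $i$-cluster containing it. For $A\subseteq V$, define
\[
\mu_A(P)=\lambda_{G[K_P]}(A\cap K_P,\,P).
\]
This is the amount that $A$ can send to $P$ inside the cluster. The next lemma recovers the connectivity of two sets from their two vectors.

\begin{lemma}\label{lem:sum}
For all $A,B\subseteq V$,
\[
\lambda_G(A,B)\le\sum_P\min\{\mu_A(P),\mu_B(P)\}\le(2L+\rho)\,\lambda_G(A,B).
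\]
\end{lemma}

\begin{proof}
Let $s_P=\min\{\mu_A(P),\mu_B(P)\}$. For each $P$, take a set of weight $s_P$ that meets all $A$--$P$ paths in $G[K_P]$, or all $B$--$P$ paths in $G[K_P]$. Consider an $A$--$B$ path whose highest level is $i$. It lies in one $i$-cluster and visits the core $P$ of that cluster. So it contains paths of both kinds and meets the set chosen for $P$. This proves the first inequality.

For the second, take for each $P$ two path packings of value $s_P$ in $G[K_P]$, one from $A$ to $P$ and one from $P$ to $B$. Begin the paths of the first with an arc from $z$, and end the paths of the second with an arc to $z$. Let $f$ be the sum of all these flows in $G_{A,B}$. Then $\fin_f(z)=\fout_f(z)=\sum_Ps_P$. A vertex $v\in V$ lies in at most one cluster per level, so $\fin_f(v)\le2Lw(v)$.

Let $d=\fin_f-\fout_f$. For $v\in P$, the value $d(v)$ is the amount of the first packing for $P$ that ends at $v$, minus the amount of the second that starts there. Hence $|d(v)|\le w(v)$ and $d(P)=0$. Routing $d$ with congestion $\rho$ turns $f$ into a circulation, and Lemma~\ref{lem:circ}(b) applies with $c=2L+\rho$.
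\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:polylog}]
By \eqref{eq:kappa} and Lemma~\ref{lem:sum}, it suffices to approximate the sums $\sum_P\min\{\mu_{N(u)}(P),\mu_{N(v)}(P)\}$ within a constant factor.

We first give the combinatorial algorithm. For a vertex $u$ and a level $i$, compute a maximum vertex-capacitated flow from $N(u)$ to the vertices of level $i$, in the subgraph induced by levels at most $i$. It is maximum in each component, so it gives $\mu_{N(u)}(P)$ for all cores of level $i$. These $nL$ flows take $\Ohat(mn)$ time. The entry $\mu_{N(u)}(P)$ is nonzero only if $K_P$ meets $N(u)$, which holds for at most $L\deg(u)$ cores. Thus all sums can be evaluated in $O(n\sum_uL\deg(u))=\Otil(mn)$ time.

For the other algorithm, apply Theorem~\ref{thm:query} with $\epsilon=1$ to each graph $G[K_P]$, with one query for each $u\in V$. Splitting into square blocks gives $\MM(n,s)=\Ohat(n s^{\omega-1})$ for $s\le n$. The clusters of one level are disjoint and $\omega\ge2$, so each level takes $\Ohat(n^\omega)$ time. Round every nonzero estimate up to a power of two, which gives a $4$-approximation. For rounded values $x,y$ we have
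\[
\min\{x,y\}=[x\ge1][y\ge1]+\sum_{j\ge1}2^{j-1}[x\ge2^j][y\ge2^j],
\]
where brackets denote indicators. There are at most $n$ cores, so $O(\log n)$ multiplications of $n\times n$ matrices give all the sums.
\end{proof}

\begin{lemma}\label{lem:bmm}
For any $1\le\alpha\le n^{O(1)}$, the Boolean product of two $n\times n$ matrices reduces in $O(n^2)$ time to $\alpha$-approximating APVC on an undirected vertex-weighted graph with $3n$ vertices.
\end{lemma}

\begin{proof}
Given $X$ and $Y$, create vertices $u_i$ and $v_l$ of weight $1$, and vertices $c_j$ of weight $\lceil2\alpha n\rceil$. Join $u_i$ to $c_j$ if $X_{ij}=1$, and $c_j$ to $v_l$ if $Y_{jl}=1$. If entry $(i,l)$ of the product is $1$, then $u_i$ and $v_l$ have a common neighbor, so $\kappa(u_i,v_l)\ge2\alpha n$. Otherwise the remaining vertices of weight $1$ separate them, so $\kappa(u_i,v_l)<2n$. An $\alpha$-approximation tells the two cases apart.
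\end{proof}

\section{The Construction of the Hierarchy}\label{sec:hier}

We obtain Lemma~\ref{lem:hier} by iterating the following decomposition, whose proof is deferred to Section~\ref{sec:decomp}. Let $\beta=\lceil\log_2 n\rceil+1$.

\begin{lemma}\label{lem:decomp}
Given a nonempty $C\subseteq V$, one can compute in $\Ohat(|V|+|E|)$ time a set $C'\subseteq V$ with $w(C')\le w(C)/\beta$ that has the following property with high probability. If $d$ is supported on $C\setminus C'$, satisfies $|d|\le w$, and sums to zero on every component of $G\setminus C'$, then $d$ is routable with congestion $\rho_0=\polylog(n)$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:hier}]
Let $C_1=V$, and obtain $C_{i+1}$ from $C_i$ by Lemma~\ref{lem:decomp} until $C_{L+1}=\emptyset$. Then $L\le1+\log_\beta(nW)=O(\log n/\log\log n)$. Let $\lev(v)$ be the largest $i$ with $v\in C_i$.

Suppose $|d|\le w$ and $d$ sums to zero on each core, and let $d_i$ be its restriction to level $i$. It is supported on $C_i\setminus C_{i+1}$. Every $i$-cluster is connected and avoids $C_{i+1}$, so it lies in one component of $G\setminus C_{i+1}$. Thus $d_i$ sums to zero on each such component and is routable with congestion $\rho_0$. Adding the flows gives $\rho=L\rho_0$.
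\end{proof}

\subsection{Proof of Lemma~\ref{lem:decomp}}\label{sec:decomp}

We use the cut-matching game of Khandekar, Rao and Vazirani, with fake edges as in \cite{CGL20} and trimming as in \cite{SW19}. A multigraph on $T$ has \emph{expansion} $\phi$ if every $Y\subseteq T$ with $|Y|\le|T|/2$ has at least $\phi|Y|$ edges to $T\setminus Y$.

\begin{theorem}[\cite{KRV09}]\label{thm:krv}
Let $|T|\le n^{O(1)}$ be even. There is a randomized strategy that runs for $R=\polylog(n)$ rounds and takes $\Otil(|T|)$ time in total. In each round it splits $T$ into equal halves and receives an arbitrary perfect matching between them. With high probability, the union of the matchings has expansion $1/2$.
\end{theorem}

One game in \cite{KRV09} has $O(\log^2|T|)$ rounds. Playing $O(\log n)$ games makes the failure probability polynomially small in $n$ also when $T$ is small.

\paragraph{Tokens.}
Let $\nu=w(C)/(8\beta|V|)$. Put every vertex of $V$ of weight less than $2\nu$ into $C'$ and delete it. These vertices weigh at most $w(C)/(4\beta)$ in total. Place $t(v)=2\lfloor w(v)/(2\nu)\rfloor$ tokens on each remaining $v\in C$, so that
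\[
\nu\, t(v)\le w(v)\le2\nu\, t(v).
\]
There are at most $w(C)/\nu=8\beta|V|$ tokens. Set
\[
\delta=\frac1{64\beta R},\qquad D=1+\Big\lceil\frac{\ln(8\beta|V|)}{\delta}\Big\rceil,\qquad \psi=2\beta D,\qquad c(v)=\Big\lceil\frac{\psi\, w(v)}{\nu}\Big\rceil .
\]
Every remaining vertex has $c(v)\le2\psi w(v)/\nu$.

\paragraph{The recursion.}
Process each remaining component $X$ whose token set $T$ is nonempty by playing the game on $T$. Given halves $T_1,T_2$, compute an integral maximum flow in $G[X]$ with vertex capacities $c$, where each token of $T_1$ supplies one unit and each token of $T_2$ absorbs one unit.

If the value is at least $(1/2-\delta)|T|$, a decomposition into paths matches that many pairs of tokens. The pairs can be found in near-linear time with dynamic trees \cite{ST83}. Call them \emph{real} edges, and complete the matching arbitrarily with at most $\delta|T|$ \emph{fake} edges.

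Otherwise, a minimum cut consists of token sets $T_1'\subseteq T_1$ and $T_2'\subseteq T_2$ and a vertex set $S$, with
\[
|T_1'|+|T_2'|+c(S)<(1/2-\delta)|T|.
\]
Both $T_1\setminus T_1'$ and $T_2\setminus T_2'$ have more than $\delta|T|$ tokens, and no component of $G[X\setminus S]$ contains tokens of both. So each component has at most $(1-\delta)|T|$ tokens. Abandon the game, add $S$ to $C'$, and recurse on these components.

The recursion has at most $D$ layers, and the sets $X$ in one layer are disjoint. Each cut has $w(S)\le\nu c(S)/\psi\le\nu|T|/(2\psi)$. All cuts together therefore weigh at most $Dw(C)/(2\psi)=w(C)/(4\beta)$.

\paragraph{Trimming.}
Suppose the game on $X$ runs to its end. For sets of tokens, let $e(\cdot,\cdot)$ count the real edges between them, and let $\chi(Y)$ count the endpoints of fake edges in $Y$. One minimum cut computation finds a set $Z\subseteq T$ minimizing
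\[
e(Z,T\setminus Z)+|Z|/4-\chi(Z).
\]
Comparison with the empty set gives $|Z|\le4\chi(T)\le8\delta R|T|=|T|/(8\beta)$.

\begin{claim}\label{cl:trim}
If the union of the matchings has expansion $1/2$, then the real edges inside $T\setminus Z$ form a graph of expansion $1/8$.
\end{claim}
\begin{proof}
Partition $T\setminus Z$ into $Y$ and $Y'$ with $|Y|\le|Y'|$. The expansion of the union gives
\[
e(Y,Y')+e(Y,Z)+\chi(Y)\ge|Y|/2 .
\]
Comparing $Z$ with $Z\cup Y$ gives
\[
e(Y,Y')-e(Y,Z)+|Y|/4-\chi(Y)\ge0 .
\]
The sum of the two inequalities is $2e(Y,Y')\ge|Y|/4$.
\end{proof}

Add to $C'$ every vertex that has more than half of its tokens in $Z$. These vertices weigh at most $4\nu|Z|$, which sums to at most $w(C)/(2\beta)$ over all completed games. With the two earlier contributions, $w(C')\le w(C)/\beta$. Each layer of the recursion makes at most $R+1$ flow computations per set $X$, so the total time is $\Ohat(|V|+|E|)$.

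\paragraph{Routing.}
With high probability, Claim~\ref{cl:trim} applies to all completed games. Let $d$ be as in the lemma. The sets $X$ with a completed game are disjoint and cover $C\setminus C'$. For each of them, $X\setminus C'$ is a union of components of $G\setminus C'$, so $d(X)=0$.

Spread $d(v)$ evenly over the tokens of $v$ outside $Z$. Each token receives at most $2w(v)/t(v)\le4\nu$ in absolute value. By Claim~\ref{cl:trim} and the max-flow min-cut theorem, these demands can be routed on the real edges with at most $32\nu$ units per edge. Replace each real edge by its path in $G[X]$. A vertex $v$ lies on at most $Rc(v)$ of the paths, so its inflow is at most $32\nu Rc(v)\le64R\psi\,w(v)$. This proves the lemma with $\rho_0=64R\psi=\polylog(n)$. \qed

\end{document}
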